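\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}\newcommand{\cO}{\mathcal O}
\newcommand{\PM}{\mathbb P\mathcal M}
\newcommand{\PMb}{\mathbb P\overline{\mathcal M}}
\newcommand{\ol}{\overline}\newcommand{\ep}{\varepsilon}
\newcommand{\area}{\mathrm{area}}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\moeb}{moeb}

\begin{document}

\title[Modularity of Teichm\"uller curves]{Modularity of Teichm\"uller curves in affine invariant submanifolds of rank two}
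\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homology classes of the non-arithmetic Teichm\"uller curves in any arithmetic affine invariant submanifold of rank two and REL zero, grouped by discriminant, are Fourier coefficients of a modular form of weight $5/2$. The constant term is the tautological class that computes the volume and the area Siegel--Veech constant of the submanifold. As applications, we determine exactly which discriminants occur, extend Bainbridge's Euler characteristic formula to all such submanifolds, and prove that the Siegel--Veech constants converge at a polynomial rate. In every stratum of Abelian differentials, this accounts for all but finitely many non-arithmetic Teichm\"uller curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu=(m_1,\dots,m_n)$ be a tuple of nonnegative integers with sum $2g-2$. The stratum $\Omega\cM_{g,n}(\mu)$ of Abelian differentials with labeled zeros of these orders carries an action of $\mathrm{GL}_2^+(\RR)$, whose orbit closures are the \emph{affine invariant submanifolds} \cite{EM,EMM}. The projectivization of a closed orbit is a \emph{Teichm\"uller curve}. Its basic invariants are its Euler characteristic, its Lyapunov exponents and its area Siegel--Veech constant $c_{\area}$.

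By a theorem of Eskin, Filip and Wright \cite{EFW}, all but finitely many non-arithmetic Teichm\"uller curves in a stratum have quadratic trace field and lie in finitely many affine invariant submanifolds $\cM$ with the following property:
\begin{equation}\label{eq:star}
\text{$\cM$ has rank two and REL zero, and it is defined over $\QQ$.}
\end{equation}
The Teichm\"uller curves in such an $\cM$ are indexed by discriminants. Which discriminants occur, and what are the invariants of the corresponding curves? These questions have been answered for a few loci, each time by using their special geometry. Our aim is to answer them for every $\cM$ satisfying \eqref{eq:star}, without a classification of these submanifolds.

We need some notation. The tangent space of $\cM$ defines an abelian surface $B$ in the Jacobian of each curve. Its polarization is a multiple of one of type $(1,N)$, for some $N=N(\cM)$. We obtain a period map $\Phi\colon\PM\to\cA_N$ between threefolds, where $\cA_N$ is the moduli space of $(1,N)$-polarized abelian surfaces. Put
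\[
v_N=\frac{N^2}{2880}\prod_{p\mid N}(1+p^{-2}).
\]
For a non-square $D>0$, let $X_D$ be the moduli space of $(1,N)$-polarized abelian surfaces with proper real multiplication by the order $\cO_D\subset\RR$ of discriminant $D$. It is a finite union of Hilbert modular surfaces. Let $W_D\subset\PM$ be the locus where $B$ has such a real multiplication and the differential is an eigenform. It is a finite union of Teichm\"uller curves, and every non-arithmetic Teichm\"uller curve in $\PM$ belongs to exactly one $W_D$. All moduli spaces, degrees and Euler characteristics are understood in the sense of stacks.

Finally, let $\PMb$ be the normalized closure of $\PM$ in the multi-scale compactification, and let $\xi$ be the first Chern class of $\cO(1)$. Chen, Goujard and M\"oller \cite{CGM} showed that the class $\xi^2$ computes $c_{\area}(\cM)$ in the same way as the class of a Teichm\"uller curve computes its own Siegel--Veech constant. Our main result is that all these classes belong to one modular form.

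\begin{theorem}\label{thm:main}
Suppose that $\cM$ satisfies \eqref{eq:star}. There is a holomorphic modular form $\sum_{D\ge0}\theta_Dq^D$ of weight $5/2$ for $\Gamma_1(4N)$, with coefficients in $H_2(\PMb,\QQ)$, such that
\[
\theta_0=\xi^2\qquad\text{and}\qquad
\theta_D=\sum_{f^2\mid D}\bigl[\,\ol W_{D/f^2}\bigr]\quad\text{for every non-square $D>0$.}
\]
\end{theorem}

For a non-arithmetic Teichm\"uller curve in $\PM$, let $\ell$ be the nonnegative Lyapunov exponent of the Galois conjugate of the tautological plane. We write $\ell(W_D)$ and $c_{\area}(W_D)$ for the averages over the components of $W_D$, weighted by Euler characteristic.

\begin{theorem}\label{thm:inv}
Suppose that $\cM$ satisfies \eqref{eq:star}, and let $D>0$ be a non-square. Then $W_D$ is nonempty if and only if $D$ is a square modulo $4N$. For such $D$ we have $\chi(X_D)\gg D^{3/2}$ and
\begin{align}
\chi(W_D)&=-\frac{\int_{\PMb}\xi^3}{v_N}\,\chi(X_D)+O(D^{1+\ep}),\label{eq:chi}\\
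\ell(W_D)&=1+\frac{\deg\Phi}{2}\cdot\frac{\chi(X_D)}{\chi(W_D)},\label{eq:ell}\\
c_{\area}(W_D)&=c_{\area}(\cM)+O(D^{-1/2+\ep}).\label{eq:sv}
\end{align}
The implied constants depend on $\cM$ and $\ep>0$. If $N\le4$, then both error terms vanish.
\end{theorem}

The error term in \eqref{eq:chi} is a M\"obius sum of coefficients of one cusp form, so $\chi(W_D)$ is determined for all $D$ by finitely many numbers. Combining Theorem~\ref{thm:main} with \cite{EFW} gives a statement about arbitrary strata. We write $\moeb$ for the M\"obius function.

\begin{cor}\label{cor:strata}
Fix a stratum of Abelian differentials. Let $\chi_D$ be the sum of the Euler characteristics of its Teichm\"uller curves with quadratic trace field and discriminant $D$. There is a holomorphic modular form $\sum a_Dq^D$ of weight $5/2$ for a congruence subgroup such that
\[
\chi_D=\sum_{f^2\mid D}\moeb(f)\,a_{D/f^2}
\]
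for all but finitely many non-square $D>0$.
\end{cor}

The first examples of the curves $W_D$ were found in genus two by Calta and McMullen \cite{Calta,McM03}. Further series lie in the Prym loci \cite{McM06}, in the gothic locus \cite{MMW}, and in a locus of \cite{EMMW}. Bainbridge \cite{Bai} proved that $\chi(W_D)=-\frac92\chi(X_D)$ in genus two. M\"oller \cite{Mol14} treated the Prym loci. M\"oller and Torres-Teigell \cite{MT} treated the gothic locus, where they found a second term in the Euler characteristic and a relation of the shape \eqref{eq:ell}. See also \cite{Ngu26} for related work on Hilbert modular surfaces and Siegel--Veech constants. For general $\cM$, it was known that the union of the $W_D$ is dense \cite[Theorem~1.7]{EFW}, and that the Lyapunov exponents converge as $D\to\infty$, without a rate \cite{BEW}. To our knowledge, neither the set of discriminants nor the order of growth of $\chi(W_D)$ had been determined in general.

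The proof is based on the idea of \cite{CGM}: dynamical invariants are intersection numbers on $\PMb$, and REL zero forces the rank to drop along the boundary, so that most boundary strata cannot contribute. We apply this idea to real multiplication. As in \cite{Bai,Mol14,MT}, we regard $W_D$ as a divisor on a surface with real multiplication, but we cut it out by a section that exists for every $\cM$. The drop in rank shows that this section has no curve of zeros in the boundary. This gives an exact formula for $[\ol W_D]$ in terms of Humbert surfaces. The classes of Humbert surfaces are modular by the theory of Hirzebruch--Zagier, van der Geer, Kudla--Millson and Borcherds \cite{HZ,vdG,KM,Bor99}. We use Borcherds' method, and show that the relations among the Humbert surfaces of non-square discriminant extend to $\PMb$ without boundary terms.

Our results concern the unions $W_D$. We do not determine their irreducible components, and we give no geometric interpretation of the coefficients $\theta_D$ for square $D>0$.

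Section~\ref{sec:background} collects facts about $\cM$ and its closure. Section~\ref{sec:rm} describes Humbert surfaces and the curves $W_D$. Section~\ref{sec:boundary} studies eigenforms at the boundary. Section~\ref{sec:intersection} contains the intersection computation and the proofs of the results above. Section~\ref{sec:examples} compares the formulas with known examples.

\section{Affine invariant submanifolds of rank two and their closures}\label{sec:background}

\subsection{The abelian surface}

We take $\cM$ to be the normalization of an orbit closure, and we assume \eqref{eq:star} throughout. Thus $\dim_\CC\cM=4$, and the projection from relative to absolute cohomology identifies the real tangent bundle of $\cM$ with a local system $A\subset H^1(X,\RR)$ of rank four. The bundles and their identification are defined over $\QQ$. Hence every cycle $c\in H_1(X,Z(\omega),\QQ)$, where $Z(\omega)$ is the set of marked zeros, defines a functional $\gamma_c\in A_\QQ^\vee$ with
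\begin{equation}\label{eq:rel}
\int_c\omega=\gamma_c([\omega])\qquad\text{locally on $\cM$.}
\end{equation}
This is the form in which we use REL zero.

The local system $A$ is symplectic \cite{AEM} and is a sub-variation of Hodge structure \cite{Fil16a}. Its monodromy is Zariski dense in $\Sp(A)$ by \cite[Corollary~1.7]{Fil17}. The space $\cM$ is algebraic \cite{Fil16b}.

Let $A_\ZZ=A\cap H^1(X,\ZZ)$. By Poincar\'e duality this lattice is the first homology of an abelian surface $B\subset\mathrm{Jac}(X)$, and restriction identifies $A_\QQ$ with $H^1(B,\QQ)$. After dividing by a positive integer, the symplectic form on $A_\ZZ$ has type $(1,N)$. This defines the map $\Phi$ to $\cA_N=\Sp(A_\ZZ)\backslash\mathbb H_2$.

\subsection{The closure}\label{sec:closure}

A point $x$ of $\PMb$ determines a multi-scale differential on a stable pointed curve, and in particular a level graph \cite{BCGGM}. The fiber of $\cO(-1)$ at $x$ is spanned by the stable differential $\omega_x$ that equals the given differential on the top level and vanishes on the lower levels.

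We use two results of Benirschke, Dozier and Grushevsky; see \cite[Section~1]{BDG} and the summary in \cite[Section~2.3]{CGM}. First, at the generic point of a boundary divisor of $\PMb$, either the level graph has two levels and no horizontal edges, or it has one level and its edges form a single cross-equivalence class. Second, the vanishing cycles in a cross-equivalence class have proportional periods on $\cM$.

The Jacobians of the stable curves form a semi-abelian scheme over $\PMb$. Over a normal base, a homomorphism of semi-abelian schemes that is defined on a dense open set extends everywhere \cite[Proposition~I.2.7]{FC}. Applying this to a multiple of the projection onto $B$, we extend $B$ to a semi-abelian scheme over $\PMb$. Let $F$ be its bundle of invariant differentials and put $\lambda_A=c_1(F)$. The bundle $F$ has rank two and contains $\cO(-1)$ as a subbundle.

Let $t(x)\in\{0,1,2\}$ be the dimension of the torus part of $B_x$. Along an arc in $\PM$ that tends to $x$, the monodromy is a product of positive Dehn twists. The space $H_1(B_x,\QQ)$ consists of the functionals on $A_\QQ$ fixed by this monodromy. The homology of the torus part is spanned by the functionals $\gamma_c$ of the vanishing cycles $c$.

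The period map extends to the Satake compactification $\cA_N^*$. It sends $x$ to the interior, to a one-dimensional cusp or to a zero-dimensional cusp according as $t(x)=0$, $1$ or $2$. The class $\lambda_A$ is the pullback of the ample class of modular forms of weight one, which we also denote by $\lambda_A$; see \cite[Section~V.2]{FC}. Siegel's volume formula gives $\int_{\cA_N^*}\lambda_A^3=v_N$.

On a resolution of $\PMb$, the Deligne extension of $A$ has vanishing rational Chern classes and is an extension of $F^\vee$ by $F$. This gives Mumford's relation $c_2(F)=\lambda_A^2/2$. Since $F(1)$ has a nowhere vanishing section, $c_2(F(1))=0$. Therefore
\begin{equation}\label{eq:quad}
\xi^2+\xi\lambda_A+\tfrac12\lambda_A^2=0
\end{equation}
as an operator on the rational homology of $\PMb$.

\subsection{Invariants as intersection numbers}

Let $\lambda$ be the first Chern class of the full Hodge bundle, and let $L$ denote the sum of the nonnegative Lyapunov exponents. For a non-arithmetic Teichm\"uller curve $W\subset\PM$ we have
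\begin{equation}\label{eq:curve}
\chi(W)=2\,\xi\cdot\ol W,\qquad
1+\ell(W)=-\frac{\lambda_A\cdot\ol W}{\xi\cdot\ol W},\qquad
L(W)=-\frac{\lambda\cdot\ol W}{\xi\cdot\ol W};
\end{equation}
see \cite{Mol06,BM}. Moreover $\ell(W)<1$ by \cite{For}. For $\cM$ itself, \cite[Section~3.2 and Corollary~1.2]{CGM} gives
\begin{equation}\label{eq:cgm}
\frac{\pi^4}{3}\int_{\PMb}\xi^3=\mathrm{Vol}(\cM)>0,\qquad
L(\cM)=-\frac{\int_{\PMb}\xi^2\lambda}{\int_{\PMb}\xi^3}.
\end{equation}
The volume formula goes back to \cite{Sau,Ngu}. Finally, $L-\frac{\pi^2}{3}c_{\area}$ depends only on the ambient stratum \cite[Theorem~1]{EKZ}.

\section{Real multiplication and Teichm\"uller curves}\label{sec:rm}

\subsection{Humbert surfaces}

The material of this subsection is classical; see \cite[Chapter~IX]{vdG}. We spell it out to fix the multiplicities.

Choose a basis $e_1,f_1,e_2,f_2$ of $A_\ZZ$ in which the only nonzero pairings are $\langle e_1,f_1\rangle=1$ and $\langle e_2,f_2\rangle=N$. With respect to the two planes $\langle e_i,f_i\rangle_\ZZ$, the self-adjoint endomorphisms of $A_\ZZ$ are the block matrices
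\[
T=\begin{pmatrix}\alpha I&N\adj(C)\\ C&\delta I\end{pmatrix},
\qquad\alpha,\delta\in\ZZ,\quad C\in M_2(\ZZ).
\]
Let $\Lambda$ be the lattice of these endomorphisms modulo scalars. Its elements are the pairs $v=(b,C)$ with $b=\alpha-\delta$. The trace-free endomorphism $T_v=2T-(\alpha+\delta)$ satisfies
\[
T_v^2=D(v):=b^2+4N\det C.
\]
With the quadratic form $D(v)/4N$, the lattice $\Lambda$ is the dual of the even lattice
\[
\Lambda_0=\{v: b\in2N\ZZ\}\cong\langle2N\rangle\oplus U\oplus U
\]
of signature $(3,2)$, where $U$ is the hyperbolic plane. The endomorphism $T$ acts on $A_\ZZ^\vee/A_\ZZ$ as the scalar $\delta$. So $b=(\alpha+\delta)-2\delta$ is invariant modulo $2N$ under $\Sp(A_\ZZ)$, and this group acts trivially on $\Lambda/\Lambda_0=\ZZ/2N$.

The map $F\mapsto\bigwedge^2F$ identifies $\mathbb H_2$ with the Hermitian domain of $\Lambda_0$, and $\det F$ with its tautological line bundle. For $D(v)>0$, the divisor $H_v=v^\perp$ is the locus where $T_v$ preserves $F$.

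For $D>0$ and $r\in\ZZ/2N$ with $D\equiv r^2\pmod{4N}$, let $X(D,r)$ be the stack of pairs $(B,v)$ such that $T_v$ is an endomorphism of $B$, $D(v)=D$ and $b\equiv r\pmod{2N}$. It is finite and unramified over $\cA_N$. Its pushforward is the Heegner divisor
\[
Z(D,r)=\sum_{D(v)=D,\ b\equiv r}H_v=Z(D,-r).
\]
On $X(D,r)$ the bundle $F$ splits into the eigenlines $F_\pm$ on which $T_v$ acts as $\pm\sqrt D$.

Let $D$ be a non-square. Every $v$ is a positive multiple of a unique primitive vector, so
\begin{equation}\label{eq:Xprim}
\coprod_rX(D,r)=\coprod_{f^2\mid D}X_{D/f^2}.
\end{equation}
The cotangent bundle of $X(D,r)$ is $F_+^2\oplus F_-^2$. The Gauss--Bonnet formula for Hilbert modular surfaces gives
\begin{equation}\label{eq:GB}
\chi(X(D,r))=4\int c_1(F_+)c_1(F_-)=2\,\lambda_A^2\cdot Z(D,r).
\end{equation}
The field $\QQ(\sqrt D)$ acts on the homology of the torus part of any degeneration of $B$, which therefore has even dimension. Hence \emph{the closure of $Z(D,r)$ in $\cA_N^*$ contains no point of a one-dimensional cusp other than the zero-dimensional cusps.}

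\begin{lemma}\label{le:XD}
Let $D>0$ be a non-square. Then $X_D$ is nonempty if and only if $D$ is a square modulo $4N$. In that case $\chi(X_D)\gg_ND^{3/2}$.
\end{lemma}

\begin{proof}
The formula for $D(v)$ shows that the condition is necessary. If $D=b^2+4Nc$, take the primitive vector $v=(b,\mathrm{diag}(1,c))$. The Lagrangian sublattice spanned by $e_1,e_2$ is the free module $\cO_De_1$. The Lagrangian lattice spanned by $f_1,f_2/N$ is stable under $T$ and dual to it. So $A_\ZZ$ has index $N$ in a unimodular lattice isomorphic to $\cO_D\oplus\cO_D^\vee$.

The stabilizers of these two lattices in $\SL_2(\QQ(\sqrt D))$ are commensurable, with indices bounded in terms of $N$. Write $D=f^2D_0$ with $D_0$ fundamental. The Hilbert modular surface of $\cO_D\oplus\cO_D^\vee$ has Euler characteristic
\[
f^3\,\zeta_{\QQ(\sqrt D)}(-1)\prod_{p\mid f}\Bigl(1-\bigl(\tfrac{D_0}{p}\bigr)p^{-2}\Bigr)\gg D^{3/2};
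\]
see \cite[Section~2]{Bai}, where the effective orbifold is used and the value is twice as large. All other components of $X_D$ have positive Euler characteristic.
\end{proof}

\subsection{Eigenforms}

The image of $\PM$ is not contained in any $Z(D,r)$. Otherwise, by analytic continuation, some $T_v$ and all its monodromy translates would preserve the Hodge structure everywhere. At a given point there are only finitely many such $v$ of given discriminant. So $v$ would have a finite orbit, contradicting Zariski density.

For non-square $D$, let $E(D,r)$ be the stack of pairs $(x,v)$ with $x\in\PM$, $D(v)=D$, $b\equiv r\pmod{2N}$ and
\begin{equation}\label{eq:eigen}
T_v\,\omega_x=\sqrt D\,\omega_x.
\end{equation}
The next lemma is a scheme-theoretic form of McMullen's observation \cite{McM03} that \eqref{eq:eigen} already implies real multiplication.

\begin{lemma}\label{le:zeroscheme}
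The stack $E(D,r)$ is a smooth curve. It is the zero scheme of the projection $\cO(-1)\to F_-$ on $\PM\times_{\cA_N}X(D,r)$. Moreover,
\begin{equation}\label{eq:Wprim}
\coprod_rE(D,r)=\coprod_{f^2\mid D}W_{D/f^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A_\CC=A_+\oplus A_-$ be the eigenspace decomposition of $T_v$. These are orthogonal symplectic planes. Period coordinates identify $\PM$ locally with an open subset of $\mathbb P(A_\CC)$, in which \eqref{eq:eigen} defines the line $\mathbb P(A_+)$. This proves smoothness.

Suppose that a line bundle $\mathcal L\subset F$ lies in $A_+$ over some base scheme. Since $F$ is Lagrangian, $F\subset\mathcal L^\perp=\mathcal L\oplus A_-$. Hence $F=\mathcal L\oplus(F\cap A_-)$ is preserved by $T_v$, and $\mathcal L\to F_-$ vanishes. The converse is clear. This proves the second claim.

Equation \eqref{eq:eigen} determines $T_v$, because $A_+$ is spanned by $\omega_x$ and $\ol\omega_x$, and $A_-=A_+^\perp$. Writing $v$ as a multiple of a primitive vector gives \eqref{eq:Wprim}.
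\end{proof}

In particular $W_D$ is closed, algebraic and locally given by real linear equations. So it is a finite union of Teichm\"uller curves.

Conversely, let $W\subset\PM$ be a non-arithmetic Teichm\"uller curve. The Galois conjugates of its tautological plane are mutually orthogonal \cite{Mol06}, and they lie in $A$ because $A$ is rational. So its trace field $K$ is quadratic, and $A$ is the sum of the tautological plane and its conjugate. The elements of $K$ that preserve $A_\ZZ$ form an order $\cO_D$, and $W\subset W_D$. We call $D$ the \emph{discriminant} of $W$. This definition makes sense for any Teichm\"uller curve with quadratic trace field and does not refer to $\cM$.

\section{Eigenforms at the boundary}\label{sec:boundary}

This section contains the two properties of the boundary that make the intersection computation exact. The first concerns its divisors.

\begin{lemma}\label{le:divisors}
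At the generic point $x$ of every boundary divisor of $\PMb$ we have $t(x)\le1$.
\end{lemma}

\begin{proof}
We use the two cases in Section~\ref{sec:closure}. If the level graph has one level, then the functionals of the vanishing cycles are proportional, so $t(x)\le1$.

If it has no horizontal edges, then $\omega_x$ has no residues. So the period of $\omega_x$ vanishes on the homology of the torus part of $B_x$. A nonzero invariant differential on a torus has a nonzero period, so $B_x$ is not a torus.
\end{proof}

The second property is a pointwise version of the drop in rank used in \cite[Lemmas~3.2 and~5.1]{CGM}.

\begin{lemma}\label{le:period}
Let $x$ be a boundary point of $\PMb$.
\begin{itemize}
\item[(i)] Let $c$ be a cycle relative to the marked points that lies on one component of the stable curve and avoids the nodes. Then $\gamma_c\in H_1(B_x,\QQ)$ and $\int_{\gamma_c}\omega_x=\int_c\omega_x$.
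\item[(ii)] If the level graph of $x$ has more than one level, then $\int_\gamma\omega_x=0$ for some nonzero $\gamma\in H_1(B_x,\QQ)$.
\item[(iii)] If the level graph of $x$ has one level, then $t(x)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an arc in $\PM$ with parameter $s$ that tends to $x$, and generators $\omega_s$ of $\cO(-1)$ converging to $\omega_x$. The cycle $c$ in (i) is fixed by the Dehn twists about the vanishing cycles. So $\gamma_c$ is invariant under monodromy, and (i) follows by taking the limit in \eqref{eq:rel}.

For (ii), let $Y$ be a component on the lowest level and let $\eta$ be the differential on it. The poles of $\eta$ are exactly the nodes on $Y$, and all its zeros are marked points. The component $Y$ carries a marked point. Otherwise $\eta$ has no zeros, so $Y$ is rational with at most two special points, contradicting stability.

We claim that $\eta$ has a nonzero period relative to the marked points. If not, then $\eta=d\varphi$ for a meromorphic function $\varphi$ that vanishes at all marked points of $Y$. Then $\varphi$ is branched only over $0$ and $\infty$, so it is the map $z\mapsto z^k$ on $\mathbb P^1$. Again $Y$ has only two special points, a contradiction.

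Choose $c$ on $Y$ with $\int_c\eta\ne0$. By the definition of the multi-scale limit,
\[
\int_c\omega_s=\epsilon(s)\Bigl(\int_c\eta+o(1)\Bigr),
\]
where $\epsilon(s)$ is nonzero for $s\neq0$ and tends to zero. By \eqref{eq:rel}, $\gamma_c\ne0$. By (i), its period against $\omega_x$ is zero.

In case (iii), $\omega_x$ has a nonzero residue at a node. The functional of the corresponding vanishing cycle is therefore nonzero.
\end{proof}

\begin{prop}\label{prop:finite}
Let $Z\to\PMb$ be a finite morphism, and let $T$ be an endomorphism of the pullback of $B$ to $Z$ such that $T^2=D$ is a positive non-square. Then only finitely many points of $Z$ lie over a boundary point $x$ at which $\omega_x$ is an eigenform of $T$.
\end{prop}

\begin{proof}
These points form a closed algebraic subset. Suppose that it contains a curve $S$. After shrinking $S$, we may assume that the level graph is constant on it. Put $K=\QQ(\sqrt D)$ and let $x$ be the image of a point of $S$. Since $K$ acts on the homology of the torus part, $t(x)$ is $0$ or $2$.

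We show that no nonzero $\gamma\in H_1(B_x,\QQ)$ has period zero. If $\gamma$ had period zero, then so would every element of $K\gamma$, as $\omega_x$ is an eigenform. If $t(x)=2$, then $K\gamma$ is the whole homology, so $\omega_x=0$. If $t(x)=0$, then $H_1(B_x,\QQ)/K\gamma$ has dimension one over $K$. All periods of $\omega_x$ are then real multiples of one number. This is impossible for a nonzero holomorphic form on an abelian surface.

By Lemma~\ref{le:period}(ii), the level graph has one level. By (iii), we have $t(x)=2$. So $H^1(B_x,\CC)$ has dimension two, and $\omega_x$ spans one of the two eigenlines of $T$. These lines are locally constant along $S$. Hence the periods of $\omega_x$ on $H_1(B_x,\QQ)$ are locally constant up to a common scalar.

By Lemma~\ref{le:period}(i), the same holds for all relative periods of $\omega_x$ on the components of the stable curve. Up to a common scalar, these periods are local coordinates on the one-level boundary stratum of the ambient compactification. So $S$ maps to a point of that compactification, contradicting finiteness.
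\end{proof}

\section{Teichm\"uller curves as intersection classes}\label{sec:intersection}

\subsection{The class of the eigenform curves}

Let $D>0$ be a non-square. On the open subset of $\PMb$ where $t=0$, the pullback $\Phi^*Z(D,r)$ is a Cartier divisor. Let $\ol Z(D,r)$ be its closure in $\PMb$. We allow it to contain boundary divisors. It does not meet the locus $t=1$.

\begin{prop}\label{prop:class}
In $H_2(\PMb,\QQ)$ we have
\[
[\ol E(D,r)]+[\ol E(D,-r)]=(2\xi+\lambda_A)\cdot\ol Z(D,r).
\]
\end{prop}

\begin{proof}
Consider the fiber product of the locus $t=0$ with $X(D,r)$ over $\cA_N$. Let $Z_i^\circ$ be its irreducible components and $k_i$ their multiplicities. Let $Z_i$ be the normalization of the closure of the image of $Z_i^\circ$, taken in the function field of $Z_i^\circ$. Then $Z_i$ is finite over $\PMb$, and $\sum k_i[Z_i]$ pushes forward to $\ol Z(D,r)$.

As $Z_i$ is normal, $T_v$ extends to an endomorphism of $B$ over $Z_i$. So the splitting $F=F_+\oplus F_-$ extends too. The inclusion $\cO(-1)\subset F$ gives sections
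\[
s_\pm\in H^0\bigl(Z_i,\Hom(\cO(-1),F_\pm)\bigr).
\]
By Lemma~\ref{le:zeroscheme}, the zero locus of $s_-$ over $\PM$ has dimension at most one. By Proposition~\ref{prop:finite}, its zero locus over the boundary is finite. Hence $s_-$ is not identically zero, and no component of its divisor lies over the boundary.

Over $\PM$, the zero scheme of $s_-$ in the fiber product is the smooth curve $E(D,r)$. In particular the fiber product is smooth along this curve, and the curve occurs with multiplicity one. Thus $\sum k_i\,\mathrm{div}(s_-|_{Z_i})$ pushes forward to $\ol E(D,r)$.

Replacing $v$ by $-v$ shows in the same way that the divisors of $s_+$ push forward to $\ol E(D,-r)$. The two line bundles have first Chern classes $\xi+c_1(F_\mp)$, whose sum is $2\xi+\lambda_A$.
\end{proof}

\subsection{Relations among Humbert surfaces}

Let $\mathfrak M_N$ be the finite-dimensional $\QQ$-vector space of holomorphic modular forms
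\[
\sum_{r\in\ZZ/2N}\ \sum_{\substack{D\ge0\\ D\equiv r^2\ (4N)}}a(D,r)\,q^{D/4N}\mathfrak e_r
\]
of weight $5/2$ for the Weil representation of $\Lambda_0$, with rational coefficients. It spans the corresponding complex space \cite{McG}, and its elements satisfy $a(D,r)=a(D,-r)$. Such a form is a cusp form if and only if all $a(0,r)$ vanish. The scalar series $\sum_D\bigl(\sum_ra(D,r)\bigr)q^D$ is modular for $\Gamma_1(4N)$, and it is cuspidal if the vector-valued form is.

We call a finitely supported family of integers $c(D,r)=c(D,-r)$ a \emph{relation} if $\sum c(D,r)a(D,r)=0$ for every form in $\mathfrak M_N$. The following statement combines \cite[Theorem~13.3]{Bor98} and \cite[Theorem~3.1]{Bor99}.

\begin{theorem}[Borcherds]\label{thm:bor}
After replacing a relation $c$ by a positive multiple, there is a meromorphic Siegel modular form $\Psi$ for $\Sp(A_\ZZ)$ of weight $c(0,0)/2$ whose divisor is $\frac12\sum_{D>0}\sum_rc(D,r)Z(D,r)$.
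\end{theorem}

\begin{prop}\label{prop:relations}
Let $c$ be a relation that vanishes at all positive square $D$. Then
\[
\sum_{D>0}\sum_rc(D,r)\,\ol Z(D,r)=c(0,0)\,\lambda_A\qquad\text{in $H_4(\PMb,\QQ)$.}
\]
\end{prop}

\begin{proof}
After passing to a power, $\Psi$ is a rational section of a line bundle on the normal variety $\cA_N^*$. The boundary of this variety has codimension two, so the divisor of $\Psi$ is the closure of its divisor in $\cA_N$. Let $p$ be a boundary point that is not a zero-dimensional cusp. Only non-square discriminants occur, so the support of the divisor does not contain $p$. By normality, $\Psi$ generates the line bundle near $p$.

The image of $\PM$ is not contained in the support of the divisor. Thus $\Phi^*\Psi$ is a nonzero rational section of a power of $\det F$. On the locus $t=0$, its divisor is the pullback of that of $\Psi$. At points with $t=1$ it has neither a zero nor a pole. By Lemma~\ref{le:divisors}, the locus $t=2$ contains no divisor. Hence
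\[
\mathrm{div}(\Phi^*\Psi)=\tfrac12\sum_{D>0}\sum_rc(D,r)\ol Z(D,r),
\]
and the class of this divisor is $\frac12c(0,0)\lambda_A$.
\end{proof}

\subsection{Modularity}

We now prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the indices $(D,r)$ for which $D$ is zero or a non-square. Each defines a coefficient functional in $\mathfrak M_N^\vee$. Assign to these functionals the classes
\[
z(0,0)=-\lambda_A,\qquad z(0,r)=0\ \ (r\ne0),\qquad z(D,r)=\ol Z(D,r)\ \ (D>0).
\]
The assignment is symmetric in $r$. By Proposition~\ref{prop:relations}, it respects every linear relation among the functionals. It therefore defines a linear map on their span, which we extend to $\mathfrak M_N^\vee$. In other words, some element of $\mathfrak M_N\otimes H_4(\PMb,\QQ)$ has the coefficients $z(D,r)$ at these indices.

Intersect this form with $\xi+\frac12\lambda_A$, and call the result $\Theta$. By \eqref{eq:quad}, its constant term is
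\[
-\lambda_A\bigl(\xi+\tfrac12\lambda_A\bigr)\mathfrak e_0=\xi^2\,\mathfrak e_0.
\]
By Proposition~\ref{prop:class}, its coefficient at $(D,r)$ is $\frac12\bigl([\ol E(D,r)]+[\ol E(D,-r)]\bigr)$ for non-square $D$. Summing over $r$ and using \eqref{eq:Wprim} gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Intersect the divisors in Theorem~\ref{thm:bor} with $\lambda_A^2$ on $\cA_N^*$. The linear algebra of the preceding proof and \eqref{eq:GB} give a form $\mathcal E\in\mathfrak M_N$ with constant term $\mathfrak e_0$ and with coefficients $-\chi(X(D,r))/2v_N$ at non-square $D$. The difference $\Theta-\xi^2\mathcal E$ has zero constant term, so it is a cusp form. Let $\beta_D\in H_2(\PMb,\QQ)$ be the coefficients of its scalar series. M\"obius inversion in \eqref{eq:Xprim} and \eqref{eq:Wprim} yields
\begin{equation}\label{eq:exact}
[\ol W_D]=-\frac{\chi(X_D)}{2v_N}\,\xi^2+\sum_{f^2\mid D}\moeb(f)\,\beta_{D/f^2}.
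\end{equation}
The coefficients of a cusp form of weight $5/2$ for a congruence subgroup are $O(D^{1+\ep})$; see \cite[Chapter~1]{Sar}. So the last sum is $O(D^{1+\ep})$ as well.

Pairing \eqref{eq:exact} with $2\xi$ and using \eqref{eq:curve} proves \eqref{eq:chi}. By Lemma~\ref{le:XD} and \eqref{eq:cgm}, the main term has size $\gg D^{3/2}$. In particular, $W_D$ is nonempty for all large non-square $D$ that are squares modulo $4N$. Pairing \eqref{eq:exact} with $\lambda$ and dividing gives
\[
L(W_D)=-\frac{\int\xi^2\lambda}{\int\xi^3}+O(D^{-1/2+\ep})=L(\cM)+O(D^{-1/2+\ep}).
\]
Since $L-\frac{\pi^2}{3}c_{\area}$ depends only on the stratum, this is \eqref{eq:sv}.

Next, \eqref{eq:quad} can be written as $(2\xi+\lambda_A)^2=-\lambda_A^2$. Hence Proposition~\ref{prop:class} gives
\[
(2\xi+\lambda_A)\cdot\bigl([\ol E(D,r)]+[\ol E(D,-r)]\bigr)=-\lambda_A^2\cdot\ol Z(D,r)=-\frac{\deg\Phi}{2}\,\chi(X(D,r)).
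\]
For the last equality, represent a multiple of $\lambda_A^2$ by a general complete intersection curve in $\cA_N^*$. It avoids the zero-dimensional cusps, so the projection formula and \eqref{eq:GB} apply. Here $\deg\Phi=0$ if $\Phi$ is not dominant.

By \eqref{eq:curve}, a Teichm\"uller curve $W$ satisfies $(2\xi+\lambda_A)\cdot\ol W=\frac12(1-\ell(W))\chi(W)$. Summing over $r$ and applying M\"obius inversion, we find
\begin{equation}\label{eq:sum}
\sum_{W\subset W_D}(1-\ell(W))\,\chi(W)=-\frac{\deg\Phi}{2}\,\chi(X_D)
\end{equation}
for every non-square $D$, where the sum runs over the components. This proves \eqref{eq:ell}.

Each term on the left of \eqref{eq:sum} is negative, and some $W_D$ is nonempty. Therefore $\deg\Phi>0$. Now \eqref{eq:sum} shows, for every non-square $D$, that $W_D$ is nonempty if and only if $X_D$ is. Lemma~\ref{le:XD} gives the congruence condition.

Finally, the cusp forms in $\mathfrak M_N\otimes\CC$ correspond to the skew-holomorphic Jacobi cusp forms of weight $3$ and index $N$. By \cite{SZ,Sko}, the latter space is isomorphic to a subspace of $S_4(\Gamma_0(N))$, which is zero for $N\le4$. In this case all $\beta_D$ vanish, and with them the error terms.
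\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strata}]
By \cite[Theorem~1.5]{EFW}, there are finitely many affine invariant submanifolds $\cM_1,\dots,\cM_k$ of rank two, defined over $\QQ$, such that all but finitely many closed orbits with quadratic trace field have codimension two in one of them. We keep only those of dimension four that lie in the given stratum. They satisfy \eqref{eq:star}.

Consider the locus where the images of two different $\cM_i$ meet, or where one of them meets itself. It is closed and invariant, so it is a finite union of affine invariant submanifolds \cite{EMM}. Each of these has REL zero and dimension less than four, so it is a closed orbit.

Hence, with finitely many exceptions, the Teichm\"uller curves of discriminant $D$ in the stratum correspond bijectively to the components of the loci $W_D\subset\PM_i$. Pair the modular form of Theorem~\ref{thm:main} for $\cM_i$ with $2\xi$, and sum over $i$. M\"obius inversion gives the claim.
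\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Genus two and the Prym loci}

For $\cM=\Omega\cM_{2,1}(2)$ we have $N=1$ and $\int\xi^3=1/640$; see \cite{Sau}. The period map has degree six, corresponding to the six Weierstrass points. Theorem~\ref{thm:inv} gives
\[
\chi(W_D)=-\frac{2880}{640}\,\chi(X_D)=-\frac92\,\chi(X_D),\qquad
\ell(W_D)=1-3\cdot\frac29=\frac13,
\]
in agreement with \cite{Bai}.

The Prym loci in genus three and four have polarizations of type $(1,2)$ and $(2,2)$, so $N=2$ and $N=1$. This explains why the formulas of \cite{Mol14} consist of a single term. In genus three, the congruence condition reads $D\equiv0,1,4\pmod8$.

\subsection{The gothic locus}

Here $N=6$ by \cite{MT}, so the discriminants that occur are the non-square $D\equiv0,1,4,9,12,16\pmod{24}$. With the three double zeros and the three regular marked points labeled, \cite[Section~6.3]{CGM} gives $\int\xi^3=13/16$ and $c_{\area}=49/(13\pi^2)$. Forgetting the labels divides the first number by $36$. Since $v_6=5/288$, the unlabeled gothic curves $G_D$ satisfy
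\[
\chi(G_D)=-\frac{13}{10}\,\chi(X_D)+O(D^{1+\ep}),\qquad
c_{\area}(G_D)=\frac{49}{13\pi^2}+O(D^{-1/2+\ep}).
\]
The space $S_4(\Gamma_0(6))$ has dimension one, so a cuspidal term is possible in \eqref{eq:exact}. This is consistent with the discovery in \cite{MT} that the Lyapunov exponents of the gothic curves vary with $D$.

\end{document}
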